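\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbb A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CV}{\mathcal V}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\eps}{\epsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\begin{document}

\title[LQG metric balls converge to $\SLE_4$ loops]{Liouville quantum gravity metric balls converge to $\SLE_4$ loops as the central charge tends to $25$}
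\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the outer boundary of a Liouville quantum gravity (LQG) metric ball, viewed modulo scaling, converges in law to the $\SLE_4$ loop as the parameter $\xi$ tends to $\infty$, that is, as the matter central charge tends to $25$. In the same limit, balls grown from a circle are described by the first passage sets of the underlying Gaussian free field, and the $1/\xi$-th powers of distances between sets converge in probability. This answers a question of Ding and Gwynne. Along the way, we show that the critical and supercritical LQG metrics are conformally covariant.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $h$ is a Gaussian free field (GFF) on a planar domain and fix $\xi>0$. The Liouville quantum gravity (LQG) metric with parameter $\xi$ is formally given by
\begin{equation}\label{eqn:formal}
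D_h^\xi(z,w)=\inf_{P\colon z\to w}\int_P e^{\xi h(x)}\,|dx|.
\end{equation}
As $h$ is only a distribution, one has to mollify it, normalize, and take a limit. This was done for subcritical $\xi$ in \cite{dddf,gmunique} and for all $\xi$ in \cite{dgtight,dgunique}. The limit is a measurable function of $h$, unique up to a deterministic factor. There is a constant $Q=Q(\xi)>0$ such that the metric is preserved by the change of coordinates
\begin{equation}\label{eqn:coord}
h\mapsto h\circ\varphi+Q\log|\varphi'|
\end{equation}
for complex affine $\varphi$. The matter central charge is $25-6Q^2$. The range $Q>2$ corresponds to $\gamma$-LQG with $Q=2/\gamma+\gamma/2$. As $\xi\to\infty$ we have $Q\to0$, so that the central charge tends to $25$.

Miller and Qian \cite{mq} proved that the geodesics of $\gamma$-LQG are singular with respect to every Schramm-Loewner evolution ($\SLE$). They expected the same of the boundaries of metric balls, and asked whether any natural set produced by an LQG metric is an $\SLE$. Later, Ding and Gwynne \cite[Problem~1.10]{dgunique} asked whether $D_h^\xi$, or at least its metric balls, has a limit as $\xi\to\infty$. We will show that these two questions are related: the limit exists, and its balls are bounded by $\SLE_4$ loops.

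The $\SLE_4$ loop measure \cite{kw,zhan,acsw}, restricted to loops which surround $0$, is the product of the Haar measure on dilations and a probability measure on shapes. We call a sample from the latter an \emph{$\SLE_4$ loop}.

\begin{theorem}\label{thm:sle}
Suppose that $h$ is a whole-plane GFF with average $0$ on $\partial\D$, and let $R_\xi>0$ be arbitrary deterministic radii. As $\xi\to\infty$, the outer boundary of $\{z:D_h^\xi(0,z)\le R_\xi\}$, scaled to have logarithmic capacity $1$, converges in law to an $\SLE_4$ loop of capacity $1$. The topology is that of Carath\'eodory convergence of the exterior domains.
\end{theorem}

The limit can be described in terms of the field. Let $h$ be a zero-boundary GFF on $\D$. For $a>0$, let $\A_a$ be its first passage set at level $a$, introduced by Aru, Lupu and Sep\'ulveda \cite{als}. This is the analog of the time interval before a Brownian motion hits $a$. The components of its complement are bounded by level lines of $h$ (see Section~\ref{subsec:fps}). For $\rho\in(0,1)$ we set $S_\rho=\{\rho\le|z|<1\}$, and we let $\CB^\xi_a(\rho)$ be the closure of $\{z:D_h^\xi(S_\rho,z)<e^{\xi a}\}$.

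\begin{theorem}\label{thm:fps}
The deterministic factors in the metrics $D^\xi$ can be chosen so that the following is true. Fix $a>0$ and $\rho\in(0,1)$. Let $(h,A)$ be any subsequential limit in law of $(h,\CB_a^\xi(\rho))$ as $\xi\to\infty$, with the Hausdorff topology on sets. Then almost surely
\begin{enumerate}[(i)]
\item $A$ contains $\A_a$, and
\item $A$ is disjoint from every component of $\D\setminus\A_a$ which is contained in $B(0,\rho)$.
\end{enumerate}
\end{theorem}

For $a\ge\pi$, all components of $\D\setminus\A_a$ are relatively compact in $\D$. In this case it follows that $\CB^\xi_a(\rho)\to\A_a$ in probability as $\xi\to\infty$ and then $\rho\to1$.

Since $\A_a$ has zero area, a fixed point is infinitely far away in the limit. One should therefore measure distances between sets. We write $K^t$ for the closed Euclidean $t$-neighborhood of $K$.

\begin{theorem}\label{thm:dist}
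Normalize $D^\xi$ as in Theorem~\ref{thm:fps}. Suppose that $h$ is a whole-plane GFF and that $K_1,K_2$ are disjoint, compact and connected. For all but countably many $t\in(0,\dist(K_1,K_2)/2)$, the variables $D_h^\xi(K_1^t,K_2^t)^{1/\xi}$ converge in probability to a positive and finite limit as $\xi\to\infty$.
\end{theorem}

The proofs require \eqref{eqn:coord} for general conformal maps. This is due to Gwynne and Miller \cite{gmconf} in the subcritical case. It was predicted in \cite{dgunique} in the remaining cases.

\begin{theorem}\label{thm:conf}
Fix $\xi>0$ and a conformal map $\varphi\colon U\to U'$. Suppose that $h$ is a whole-plane GFF plus a continuous function. Almost surely, for every path $P$ in $U$, the length of $P$ for the field $h\circ\varphi+Q\log|\varphi'|$ equals the length of $\varphi\circ P$ for $h$.
\end{theorem}

The closest earlier work is by Kavvadias \cite{kav}, who singled out $(D_h^\xi)^{1/\xi}$ as the quantity to study and proved a tightness result for it as $\xi\to\infty$. Level set percolation was used in \cite{dgs} to show that $Q>0$, and a coupling of supercritical LQG with $\CLE_4$ was constructed in \cite{ag}.

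Theorem~\ref{thm:fps} is plausible because the $1/\xi$-th power of the integral in \eqref{eqn:formal} formally tends to $\exp(\max_Ph)$. However, the mollification is removed \emph{before} $\xi\to\infty$, and $\max_Ph$ has no meaning. The main task is to show that the field has constant boundary values outside a limiting ball. This is the analog of the height gap lemma of Schramm and Sheffield \cite{ss09} for the discrete GFF, although the proof is different. We do not address the limit of the geodesics, or the convergence in Theorem~\ref{thm:sle} in the uniform topology on curves.

\subsection*{Outline}
Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:tight} we prove tightness, in the form which we need. In Section~\ref{sec:crit} we view short paths as a percolation model in the hyperbolic disk and find a critical level $u_*$. Below $u_*$, short paths cannot reach the boundary, which confines the ball to a first passage set. Above $u_*$, the expected number of places which they reach grows exponentially. In Section~\ref{sec:contact} we show that short paths outside a metric ball approach it in only subexponentially many places. Comparing the two counts bounds the boundary values from below, and we deduce Theorem~\ref{thm:fps} in Section~\ref{sec:ident}. Theorems~\ref{thm:sle} and~\ref{thm:dist} are proved in Section~\ref{sec:final}. Theorem~\ref{thm:conf} is proved in Appendix~\ref{app:conf}, independently of Sections~\ref{sec:tight}--\ref{sec:final}.

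\section{Preliminaries}\label{sec:prelim}

\subsection{The Gaussian free field}
We use the inner product $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$. We write $h_r(z)$ for the average of $h$ on $\partial B(z,r)$, and $\Ann(z;r,s)=B(z,s)\setminus\ol{B(z,r)}$. Suppose that $h$ is a zero-boundary GFF and $\|f\|_\nabla\le M$. By the Cameron-Martin formula, for every functional $F\ge0$,
\begin{equation}\label{eqn:cm}
\E\big[F(h+f);\,|(h,f)_\nabla|\le M\big]\le C_M\,\E[F(h)].
\end{equation}

A random closed set $A\subseteq\ol\D$ is \emph{local} for a zero-boundary GFF $h$ on $\D$ if there is a distribution $\Fh_A$, harmonic off $A$, such that given $(A,\Fh_A)$ the field $h-\Fh_A$ is a zero-boundary GFF on $\D\setminus A$. All of our local sets are connected and contain $\partial\D$. We use the following standard facts; see \cite[Section~3]{ss13} and \cite[Section~2]{als}.
\begin{enumerate}[(L1)]
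\item If $A_n$ are local, then $(h,A_n,\Fh_{A_n})$ is tight and every limit is a local set coupling. (The Green's functions of $\D\setminus A_n$ converge by the Beurling estimate.)
\item If $A,A'$ are local and $A'$ is determined by $h$, then $A\cup A'$ is local. The conditional law of $h$ given $(A\cup A',\Fh_{A\cup A'})$ is unchanged if we also condition on $(A,\Fh_A)$ and $(A',\Fh_{A'})$.
\item The decomposition of $h$ on a component of $\D\setminus A$ into harmonic and zero-boundary parts is determined by $h$ and that component.
\end{enumerate}

\subsection{First passage sets and $\SLE_4$ loops}\label{subsec:fps}
The set $\A_a$ is the unique local set for which $\Fh_{\A_a}=a-\nu_a$, where $\nu_a$ is a positive measure carried by $\A_a$. It is determined by $h$, increases with $a$, and a.s.\ misses any given point of $\D$. Let $O_a(z)$ be the component of $\D\setminus\A_a$ containing $z$, and put $O_a=O_a(0)$. We write $\CR$ for the conformal radius seen from $0$. The following facts are from \cite{als,asw}.
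\begin{enumerate}[(F1)]
\item Inside $O_a(z)$, the set $\A_{a+b}$ is the first passage set of $h-a$ at level $b$.
\item The variable $-\log\CR(O_a)$ has the law of the hitting time of $a$ by a standard Brownian motion. In particular, for fixed $a$, a.s.\ $O_a(z)=\bigcup_{b>a}O_b(z)$ and $\A_a$ is the closure of $\bigcup_{b<a}\A_b$.
\item The field determines a nested $\CLE_4$. Its boundary values inside the successive loops around $0$ form a simple random walk with steps $\pm\pi$, independent of the loops. If $a$ is a positive multiple of $\pi$, then $\partial O_a$ is the first loop with value $a$. In particular, $O_a$ shrinks to $\{0\}$ as $a\to\infty$.
\end{enumerate}

By \cite{kw,acsw}, the law of the $\SLE_4$ loop is invariant under $z\mapsto1/z$ and is stationary for the Markov chain of shapes of nested $\CLE_4$ loops. The Riemann map of the $n$th loop is a composition $F_n$ of $n$ i.i.d.\ maps, and $F_n\to0$. Let $F$ be the Riemann map of an independent $\SLE_4$ loop with $F'(0)=1$. Then $F\circ F_n/F_n'(0)$ has the law of $F$, and it differs from $F_n/F_n'(0)$ by $o(1)$ on compact sets. Together with (F3), this gives:
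\begin{enumerate}[(F1)]
\setcounter{enumi}{3}
\item As $a\to\infty$ along multiples of $\pi$, the domain $O_a/\CR(O_a)$ converges in law in the Carath\'eodory sense to the inside of an $\SLE_4$ loop.
\end{enumerate}

\subsection{The LQG metric}
We recall the following from \cite[Section~1]{dgunique}, for $h$ a whole-plane GFF plus a continuous function. The metric $D_h$ is a lower semicontinuous length metric which may take the value $\infty$. Two nondegenerate continua in a connected open set are a.s.\ joined within it by a path of finite length. The lengths $\ell_h(P)$ of paths in an open set $U$ are determined by $h|_U$ (locality). Almost surely, for every continuous $f$, adding $f$ to $h$ multiplies the length element by $e^{\xi f}$ (Weyl scaling).

We say that a field on an open set is \emph{of GFF type} if, on each relatively compact open subset, it can be coupled to equal a whole-plane GFF plus a continuous function. This class contains zero-boundary GFFs and is preserved by conformal maps. Locality defines $\ell_h$ for such fields. Metric balls are local sets by locality and \cite[Lemma~3.9]{ss13}.

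We define the \emph{height} of a path by
\[ H_h(P)=\xi^{-1}\log\ell_h(P).\]
The height of a family of paths is the infimum of their heights. In particular, $H_h(S,T)=\xi^{-1}\log D_h(S,T)$. A \emph{circuit} in an annulus is a loop which separates its two boundary components. We will use the following properties without further comment.
\begin{itemize}
\item A concatenation of $m$ paths of height less than $u$ has height less than $u+\xi^{-1}\log m$.
\item We have $\min_Pf\le H_{h+f}(P)-H_h(P)\le\max_Pf$.
\item By Theorem~\ref{thm:conf}, $H_h(\varphi\circ P)=H_{h\circ\varphi}(P)+O(Q)$, uniformly over paths in a compact set. By conditioning, this also applies when $\varphi$ uniformizes a complementary component of a local set.
\item For a zero-boundary GFF, the heights of finitely many families of paths in a compact set satisfy the FKG inequality. This follows from Pitt's theorem \cite{pitt} and the white noise decomposition, as in \cite{gmconfluence}, since heights are increasing and Lipschitz under the addition of continuous functions.
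\end{itemize}

\subsection{Decoupling}
Let $d$ be the hyperbolic metric of curvature $-1$ on $\D$, and let $\Delta_v(r)$ be the hyperbolic disk of radius $r$ about $v$. Put $\CV_0=\{0\}$. For integers $k\ge1$, let $\CV_k$ be a maximal $\frac12$-separated subset of $\partial\Delta_0(k)$, so that $|\CV_k|\le Ce^k$. The disks $\Delta_v(1)$ for $v\in\CV=\bigcup_k\CV_k$ cover $\D$. We join two vertices if their disks meet, which gives a graph of bounded degree.

Part (i) of the next lemma is a version of the near-independence across scales introduced in \cite{mq}.

\begin{lemma}\label{lem:decouple}
There is a universal $q$ such that $\p[\bigcap_iE_i]\le\prod_i\p[E_i]^{1/q}$ in both of the following cases.
\begin{enumerate}[(i)]
\item The $r_i$ are distinct powers of $2$, and $E_i$ is determined by $h$ modulo additive constant on $\Ann(z;r_i/4,5r_i)$. Here $h$ is a whole-plane GFF, or a zero-boundary GFF on a domain containing each $B(z,6r_i)$.
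\item The $v_i\in\CV$ are distinct, $h$ is a zero-boundary GFF on $\D$, and $E_i$ is determined by $h$ on $\Delta_{v_i}(4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the covariance matrix of a Gaussian vector $(X_1,\ldots,X_n)$, with vector components $X_i$, is at most $q$ times its block diagonal part. Then $\E\prod F_i(X_i)\le\prod\|F_i(X_i)\|_q$ for $F_i\ge0$, by \cite[Theorem~1]{cdp}. By martingale convergence, it is thus enough to show that $\Var(h,\sum f_i)\le q\sum\Var(h,f_i)$. Here $f_i$ is a test function on the $i$th region, with mean zero in case (i).

Recall that $\Var(h,f)^{1/2}=\sup\{\int fg:\|g\|_\nabla\le1\}$. Let $\chi_i$ be cutoffs equal to $1$ on the regions, obtained from a single function by dilations or M\"obius maps. Put $g_i=\chi_i(g-c_i)$, where $c_i$ is the mean of $g$ on the support of $\chi_i$ in case (i) and $c_i=0$ in case (ii). Then $\int f_ig=\int f_ig_i$. Moreover, $\sum\|g_i\|_\nabla^2\le q\|g\|_\nabla^2$ by the Poincar\'e inequality in case (i) and by Hardy's inequality in case (ii). The Cauchy-Schwarz inequality completes the proof.
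\end{proof}

Put $p_0=32^{-q}$. Union bounds give the following two consequences.
\begin{enumerate}[(D1)]
\item Suppose that $h$ is a whole-plane GFF, that the events $E(z,r)$ are as in (i) and have probability at least $1-p_0$, and that $W$ is bounded. With probability at least $1-C_W2^{-K}$, for each $z\in2^{-2K-2}\Z^2\cap W$ the event $E(z,r)$ occurs for some dyadic $r\in[2^{-2K},2^{-K}]$.
\item Suppose that the events ``$v$ is bad'' are as in (ii) and have probability at most $p$. The probability that some connected set of $m$ vertices containing $0$ has at least $\eps m$ bad vertices is at most $(Cp^{\eps/q})^m$.
\end{enumerate}

\section{Tightness}\label{sec:tight}

In this section $h$ is a whole-plane GFF. We provisionally normalize $D^\xi$ so that, when $h_1(0)=0$, the height of the crossings of $\Ann(0;1,2)$ has $0$ as a $p_0$-quantile. The use of a small quantile, of conformal maps to compare crossings, and of percolation to improve tails follows \cite{dddf}.

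\begin{proposition}\label{prop:tight}
As $\xi\to\infty$, the height of the long crossings of any fixed rectangle is tight. The heights of all paths of diameter at least $\delta>0$ in a fixed bounded set are bounded below in probability.
\end{proposition}

By concatenation and Weyl scaling, the heights of circuits in fixed annuli and of crossings of fixed tubes are then tight for every field of GFF type.

By scaling, (D1) applies to the events
\begin{equation}\label{eqn:across}
E(z,r)=\{\text{all crossings of }\Ann(z;r,2r)\text{ have height at least }h_r(z)+Q\log r\}.
\end{equation}
A path of diameter at least $\delta$ crosses all of the annuli in (D1) around some grid point, if $K$ is large. This proves the lower bound in the proposition.

For the upper bound we use a decomposition with finite range. Let $W$ be a white noise on $\C\times(0,\infty)$ and let $k$ be a smooth radial function supported in $\D$. Put
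\[\psi_\eps(x)=\int_0^\eps\!\!\int_\C t^{-3/2}k((x-y)/t)\,W(dy,dt).\]
For $\eps=\infty$ the spectral density is a multiple of $|p|^{-2}$. After normalizing $k$ we may therefore write $h=\psi_\eps+g_\eps$, where $g_\eps$ is smooth and independent of $W$ on $\C\times(0,\eps)$ for each $\eps\le1$. (This fixes the additive constant by $g_1(0)=0$.)

The proof of the next lemma adapts the link between revealment and the Fourier spectrum from \cite{sst}.

\begin{lemma}\label{lem:zeroone}
Let $X^\xi$ be the height of the paths in a closed ellipse which join two given disjoint closed boundary arcs. Suppose that $X^\xi\to X$ in law in $(-\infty,\infty]$ along a sequence $\xi\to\infty$. Then $p=\p[X<\infty]$ is $0$ or $1$.
\end{lemma}

\begin{proof}
Fix $\delta>0$ and choose $M$ with $\p[X<M]\ge p-\delta$. We then choose $K$ large, $\eps$ small and $L$ large, in this order. Tile the plane by square cells centered at the points $z\in2^{-2K-2}\Z^2$. Call the cell of $z$ \emph{blocked} if the average of $g_\eps$ on $\partial B(z,r)$ exceeds $M+2$ for every dyadic $r\in[2^{-2K},2^{-K}]$. Recall that $t\mapsto h_{e^{-t}}(z)$ is a Brownian motion. By Brownian scaling, each cell near the ellipse is blocked with probability at least a universal $c>0$, once $K$ is large and $\eps$ is small.

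Let $F$ be the indicator that some path of the family has $\psi_\eps$-height less than $L$. Let $G\le F$ be the indicator that there is such a path which avoids $\ol{B(z,2^{-2K-1})}$ for every blocked $z$. Since $g_\eps$ is a.s.\ bounded on the ellipse, $\limsup\E F\le p$.

With probability at least $1-\delta$ the following three statements hold near the ellipse: the conclusion of (D1) for \eqref{eqn:across} is true; the finitely many relevant circle averages of $\psi_\eps$ lie in $[-1,1]$; and $|g_\eps|\le L-M$. On this event, and for $\xi$ large, any path of the family which meets a blocked disk has $h$-height at least $M$. Thus $X^\xi<M$ implies $G=1$. Consequently $\liminf\E G\ge p-2\delta$ and $\limsup\E(F-G)^2\le2\delta$.

Now $F$ is a function of the restrictions of $W$ to finitely many sets of the form $\text{cell}\times(0,\eps)$. Let $F=\sum_SF_S$ be its Hoeffding decomposition, indexed by sets $S$ of cells. Given $g_\eps$, the variable $G$ depends only on the noise in the unblocked cells. Hence
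\[\E(F-G)^2\ge\sum_S\E[F_S^2]\,\p[S\text{ contains a blocked cell}]\ge c\,\Var F.\]
Letting $\xi\to\infty$ and then $\delta\to0$ gives $p(1-p)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
It remains to find, in any sequence $\xi\to\infty$, a subsequence along which the height of long crossings is bounded above in probability. Choose an ellipse $\mathcal E'$ which is longer and thinner than the rectangle, and arcs $I',J'$ at its two ends. We do this so that every path in $\mathcal E'$ from $I'$ to $J'$ contains a long crossing.

A crossing of $\Ann(0;1,2)$ crosses one of finitely many small rectangles the short way. It therefore crosses one of finitely many ellipses $\mathcal E$ between two disjoint arcs $I,J$. After subdividing the arcs, we may assume that for each triple $(\mathcal E,I,J)$ some conformal map $\mathcal E\to\mathcal E'$ takes $I$ into $I'$ and $J$ into $J'$. This map extends conformally across $\partial\mathcal E$.

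By our normalization, along a subsequence some triple has $p>0$ in Lemma~\ref{lem:zeroone}, hence $p=1$. Theorem~\ref{thm:conf} transfers this to $(\mathcal E',I',J')$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $Y$ be the least total height of a circuit in $\Ann(0;1,e)$ together with a crossing of $\Ann(0;1,e^2)$, for the field $h-h_{|\cdot|}(0)$. There is $\theta>0$ such that $\E e^{\theta Y}$ stays bounded as $\xi\to\infty$.
\end{lemma}

\begin{proof}
Call a $3\eps\times\eps$ rectangle with corners in $\eps\Z^2$ open if it has a long crossing of $\psi_\eps$-height at most $M$. These events have a range of dependence of order $\eps$. By scaling and Proposition~\ref{prop:tight}, their probabilities are as close to $1$ as we like if $M$ and $\xi$ are large, uniformly in $\eps\le1$. By the Peierls argument, with probability $1-O(\eps)$ the two paths can be assembled from crossings of $O(\eps^{-2})$ open rectangles. Also, with probability $1-O(\eps)$ the smooth field $g_\eps$ and the function $|h_{|\cdot|}(0)|$ are at most $C\log\eps^{-1}$ on the annulus. Hence $\p[Y>M+C'\log\eps^{-1}]=O(\eps)$.
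\end{proof}

\section{The critical height}\label{sec:crit}

In Sections~\ref{sec:crit}--\ref{sec:ident}, $h$ is a zero-boundary GFF on $\D$. Fix integers $k\ge3$ and $L\ge2$, and a point $w$ with $d(0,w)=k$. Let $Y_{k,L}$ be the height of the paths from $\Delta_0(1)$ to $\Delta_w(1)$ which stay within distance $L$ of the hyperbolic segment $[0,w]$. Let $Z$ be the height of the circuits in $\Delta_0(2)\setminus\ol{\Delta_0(1)}$.

Until the proof of Theorem~\ref{thm:fps}, we let $\xi\to\infty$ along a sequence for which these variables, and the pairs $(m_z,U)$ of Section~\ref{sec:contact}, converge in law. There are countably many of them, so every sequence has such a subsequence. Let $\theta_{k,L}(u)$ and $c(u)$ be the probabilities that the limits of $Y_{k,L}$ and $Z$ are less than $u$. Subtracting a bump function from $h$ and using Proposition~\ref{prop:tight} shows that $c(u)>0$ for all $u$. Define
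\[u_*=\inf\{u: c(u)\theta_{k,L}(u)>e^{-k}\text{ for some }k,L\}.\]
Supermultiplicativity is compared with volume growth in a similar way in \cite{hut}.

\begin{proposition}\label{prop:crit}
The number $u_*$ is finite, and the following hold.
\begin{enumerate}[(i)]
\item Suppose that $u>u_*$. There are $k,L$ and $\eta>0$ such that, whenever $d(v,w)$ is a positive multiple of $k$,
\[\liminf_\xi\p\left[\begin{array}{c}\text{a path of height}<u\text{ joins }\Delta_v(1)\text{ to }\Delta_w(1)\\ \text{within distance }L\text{ of }[v,w]\end{array}\right]\ge e^{-(1-\eta)d(v,w)}.\]
\item Suppose that $u<u_*$. For every $R$,
\[\lim_{K\to\infty}\limsup_\xi\p\big[H_h(\Delta_0(R),\partial\Delta_0(K))<u\big]=0.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Proposition~\ref{prop:tight} gives $c(u)\theta_{3,2}(u)\to1$ as $u\to\infty$, so $u_*<\infty$. For the lower bound, call $v\in\CV$ bad if $\Delta_v(2)$ contains a path of diameter at least $1/4$ and height less than $u$. This is unlikely when $u$ is very negative. If $Y_{k,L}<u$, then there is a connected set of at least $k/6$ bad vertices which contains $0$. By (D2), for very negative $u$ we have $\theta_{k,L}(u)\le e^{-k}$ for all $k,L$. Thus $u_*>-\infty$.

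For (i), choose $u'<u$ and $k,L,\eta$ with $c(u')\theta_{k,L}(u')\ge e^{-(1-\eta)k}$. Divide $[v,w]$ into segments of length $k$. Require a path of height less than $u'$ along each segment and a circuit of height less than $u'$ around each division point. Consecutive paths meet the same circuit. The claim now follows from the FKG inequality and M\"obius invariance.

We turn to (ii). By covering $\Delta_0(R)$ with unit disks, we may take $R=1$. Let $E_k$ be the event that $H_h(\Delta_0(1),\partial\Delta_0(k))<u$.

\emph{Step 1: the cluster is thin at many radii.} Let $\CC(h)$ be the set of $v\in\CV$ such that $\Delta_v(1)$ is joined to $\Delta_0(1)$ by a path in $\ol{\Delta_0(K)}$ of height less than $u$. This set is connected, and $|\CC|\ge K/3$ on $E_K$. Take $u'\in(u,u_*)$. For $v\in\CV_k$ with $k\ge3$, the definition of $u_*$ gives $\limsup\p[v\in\CC]\le e^{-k}/c(u')$. Hence for every $N$,
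\begin{equation}\label{eqn:small}
\limsup_\xi\p[|\CC|>NK]\le C/N.
\end{equation}

Let $0\le\phi_v\le1$ be M\"obius images of a single bump function, equal to $1$ on $\Delta_v(2)$ and supported in $\Delta_v(3)$. We now call $v$ bad if $|(h,\phi_v)_\nabla|>M$, or if $\Delta_v(2)\setminus\Delta_v(1)$ has a crossing of height less than $u-M$. By Proposition~\ref{prop:tight} and (D2), we can choose $M=M(N)$ so that the following holds, outside an event whose probability tends to $0$ as $\xi\to\infty$ and then $K\to\infty$. If $E_K$ occurs and $|\CC|\le NK$, then $\CC$ has at most $K/100$ bad vertices.

Let $E$ be the event that $E_K$ occurs, $|\CC|\le NK$, and $\CC$ has at most $K/100$ bad vertices. Put $\CC_k=\{v\in\CC:|d(0,v)-k|\le4\}$. Call an integer $k\in[10,K]$ \emph{thin} if $|\CC_k|\le100N$ and $\CC_k$ has no bad vertex. Each vertex belongs to at most nine of the sets $\CC_k$. So on $E$, and for $K$ large, at least $K/2$ values of $k$ are thin.

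\emph{Step 2: blocking the cluster.} Suppose that $E$ occurs and that $k$ is thin. For $\Pi\subseteq\CC\cap\CV_k$, write $h^\Pi=h+M\sum_{v\in\Pi}\phi_v$. If $\Pi=\CC\cap\CV_k$, then $h^\Pi\notin E_k$. Indeed, a path realizing $E_k$ for $h^\Pi$ would end in $\Delta_v(1)$ for some $v\in\Pi$, and crossing the annulus around $v$ now requires height at least $u$.

Choose a minimal $\Pi$ with $h^\Pi\notin E_k$. It is nonempty. For each $v\in\Pi$, some path realizes $E_k$ for $h^{\Pi\setminus\{v\}}$, and this path must meet $\Delta_v(3)$. Its part before it first hits $\ol{\Delta_v(3)}$ has $h^\Pi$-height less than $u$. Since also $\CC(h^\Pi)\subseteq\CC(h)$, the field $h'=h^\Pi$ satisfies
\begin{equation}\label{eqn:image}
h'\in E_{k-3}\setminus E_k,\qquad|\CC_k(h')|\le100N,\qquad d(v,\CC_k(h'))\le4\ \text{ for all }v\in\Pi.
\end{equation}
By \eqref{eqn:cm}, the probability that $E$ occurs, $k$ is thin and a given $\Pi$ is chosen is at most $C_N$ times the probability that $h$ itself satisfies \eqref{eqn:image}. For a given field, \eqref{eqn:image} holds for at most $C_N$ sets $\Pi$. Summing over $\Pi$ and $k$, we obtain
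\[\tfrac K2\,\p[E]\le C_N^2\sum_k\p[E_{k-3}\setminus E_k]\le3C_N^2.\]
Together with \eqref{eqn:small}, this proves (ii) upon letting $K\to\infty$ and then $N\to\infty$.
\end{proof}

\section{Near-contacts}\label{sec:contact}

Put $S=S_{1/2}$. Let $T\subseteq B(0,1/2)$ be a finite union of closed dyadic squares, and write $U=U(h)=H_h(S,T)$. Let $\eps=2^{-j}$. For $z\in\frac\eps4\Z^2\cap B(0,3/4)$ with $\dist(z,T)\ge\eps^{1/2}$, put
\[m_z=\max\{H_h(S,B(z,\eps)),\,H_h(T,B(z,\eps))\}\in[-\infty,\infty).\]
Let $N_j^T(u)$ be the number of such $z$ with $m_z<u\le U$. It counts the places where the clusters of $S$ and $T$ at height $u$ nearly touch without being connected.

\begin{proposition}\label{prop:contact}
For Lebesgue-a.e.\ $u$, the limits $n_j^T(u)=\lim_\xi\E N_j^T(u)$ exist, and $\sum_j2^{-\eta j}n_j^T(u)<\infty$ for all $T$ and all $\eta>0$.
\end{proposition}

The proof rests on a substitute for Russo's formula. Fix a smooth $0\le\phi\le1$ which equals $1$ on $B(0,2)$ and is supported in $B(0,3)$. Put $\phi_{x,r}=\phi((\cdot-x)/r)$.

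\begin{lemma}\label{lem:russo}
For each $M>0$ there is $C_M$ such that, for all $\xi$ and all $r\le1/100$,
\[\sum_{x\in\frac r4\Z^2\cap B(0,7/8)}\E\big[U(h)-U(h-M\phi_{x,r});\,|(h,\phi_{x,r})_\nabla|\le M\big]\le C_M.\]
\end{lemma}

\begin{proof}
Choose an integer $n$ with $t=M/n\le1/\xi$, and put $G_x(h)=U(h+t\phi_{x,r})-U(h)\ge0$. Take a path from $S$ to $T$ whose length is within a factor $1+\delta$ of the minimum, and let $\mu$ be its normalized length measure. By Weyl scaling,
\[G_x(h)\le\xi^{-1}\log\Big((1+\delta)\int e^{\xi t\phi_{x,r}}\,d\mu\Big)\le\delta/\xi+2t\int\phi_{x,r}\,d\mu.\]
The bumps have bounded overlap. Summing over $x$ and letting $\delta\to0$ thus gives $\sum_xG_x(h)\le Ct$. Now
\[U(h)-U(h-M\phi_{x,r})=\sum_{i=1}^nG_x(h-it\phi_{x,r}).\]
We apply \eqref{eqn:cm} to each term, noting that $\|\phi_{x,r}\|_\nabla=\|\phi\|_\nabla$. This bounds the sum in the lemma by a constant depending on $M$ times $n\,\E\sum_xG_x(h)\le CM$.
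\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contact}]
The limits exist for all but countably many $u$, because the pairs $(m_z,U)$ converge in law. Fix $\eta\in(0,1/2)$ and a bounded interval $I$, and let $j$ be large.

Call $(x,r)$ \emph{good} if $|(h,\phi_{x,r})_\nabla|\le M$ and the height of the circuits in $\Ann(x;r,2r)$ exceeds that of its crossings by at most $M$. By Proposition~\ref{prop:tight} and scaling, this has probability close to $1$ for large $M$ and $\xi$, uniformly in $x\in B(0,7/8)$ and $r\le1/100$. For each $z$ and each dyadic $r\in[4\eps,\eps^{1-\eta}]$, let $x(z,r)$ be a point of $\frac r4\Z^2$ nearest to $z$. By Lemma~\ref{lem:decouple}(i) we can fix $M=M(\eta)$ so that, for each $z$, the probability that none of the pairs $(x(z,r),r)$ is good is $O(\eps^3)$.

Suppose that $(x,r)=(x(z,r),r)$ is good. Every path from $T$ to $B(z,\eps)$ crosses $\Ann(x;r,2r)$. For the field $h-M\phi_{x,r}$, the circuits in this annulus therefore have height at most $m_z$. Such a circuit meets each path from $T$ to $B(z,\eps)$. It also meets each path from $S$ to $B(z,\eps)$, unless it meets $S$ itself. Consequently
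\[(U(h)-m_z)_+\le U(h)-U(h-M\phi_{x,r})+\xi^{-1}\log3.\]
A given pair $(x,r)$ arises from $O(\eps^{-2\eta})$ points $z$, and there are at most $j$ values of $r$. Since $\int_IN_j^T(u)\,du\le\sum_z\min\{|I|,(U-m_z)_+\}$, Lemma~\ref{lem:russo} gives
\[\int_I\E N_j^T(u)\,du\le C\big(j\eps^{-2\eta}+\eps^{-2}\xi^{-1}+\eps\big).\]
By Fatou's lemma, $\int_In_j^T(u)\,du\le Cj2^{2\eta j}$. Hence $\sum_j2^{-3\eta j}n_j^T(u)<\infty$ for a.e.\ $u\in I$. Only countably many $T$, $\eta$ and $I$ need to be considered.
\end{proof}

\section{Identification of the limit: Proof of Theorem~\ref{thm:fps}}\label{sec:ident}

We define $\CB_u^\xi(\rho)$ for all $u\in\R$ as in the introduction. By a \emph{limit} of this ball we mean a subsequential limit $(h,A,\Fh_A)$ as in (L1). Any measurable function of $h$, such as $\A_a$, converges jointly with it. We write $\Omega$ for the component of $\D\setminus A$ containing $0$.

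\begin{lemma}\label{lem:barrier}
Let $A$ be a limit of $\CB_u^\xi(\rho)$, and let $a>0$ satisfy $a\ge u-u_*$. Almost surely, $A$ meets no component of $\D\setminus\A_a$ which is contained in $B(0,\rho)$. In particular, $0\notin A$.
\end{lemma}

\begin{proof}
By (F2) we may assume that $a>u-u_*$. Fix a rational $z$ and let $\varphi\colon\D\to O_a(z)$ be the Riemann map. Then $\wt h=h\circ\varphi-a$ is a zero-boundary GFF independent of $\varphi$. Suppose that $O_a(z)\subseteq B(0,\rho)$ and that $\CB_u^\xi(\rho)$ meets $\varphi(\Delta_0(R))$. Then for each $K>R$,
\[H_{\wt h}(\Delta_0(R),\partial\Delta_0(K))<u-a+o(1).\]
As $u-a<u_*$, the probability of this event tends to $0$ by Proposition~\ref{prop:crit}(ii). The last assertion follows from (F3) by taking $a$ large.
\end{proof}

\subsection{Boundary values}

\begin{proposition}\label{prop:large}
For each $\eps>0$ there is $u_0$ such that the following is true for a.e.\ $u\ge u_0$. Every limit of $\CB_u^\xi(1/2)$ satisfies $\p[\Omega=O_{u-u_*}]\ge1-\eps$.
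\end{proposition}

The main step is the following lower bound on the boundary values.

\begin{lemma}\label{lem:gap}
Let $u$ be as in Proposition~\ref{prop:contact}, and let $A$ be a limit of $\CB_u^\xi(1/2)$. Almost surely, if $\Fh_A$ is bounded above on $\Omega$, then $\Fh_A\ge u-u_*$ on $\Omega$.
\end{lemma}

\begin{proof}
Put $a=u-u_*$. Let $\varphi\colon\D\to\Omega$ be the Riemann map with $\varphi(0)=0$ and $\varphi'(0)>0$, and let $g=\Fh_A\circ\varphi$.

\emph{Step 1: two a priori bounds.} The supremum of $|h_r(z)|/\log r^{-1}$ over $|z|\le1/2$ and $r\le1/4$ is integrable. If $\ol{B(z,r)}\subseteq\Omega$, then $\Fh_A(z)$ is the conditional mean of $h_r(z)$. Koebe's theorem gives $\dist(\varphi(w),\partial\Omega)\ge ce^{-2d(0,w)}$. Therefore, for a random finite $C$,
\begin{equation}\label{eqn:growth}
|g(w)|\le C(1+d(0,w))\quad\text{for all }w\in\D.
\end{equation}

Write $\CB^\xi=\CB_u^\xi(1/2)$ and $\Fh^\xi=\Fh_{\CB^\xi}$, and define $\varphi^\xi,g^\xi$ accordingly. Couple so that $(\CB^\xi,\Fh^\xi)\to(A,\Fh_A)$ a.s. Then $\varphi^\xi\to\varphi$ and $g^\xi\to g$ locally uniformly. Put
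\[\Xi_j^T=\liminf_\xi\E[N_j^T(u)\mid\CB^\xi,\Fh^\xi].\]
By Fatou's lemma and Proposition~\ref{prop:contact}, a.s.\ for every $T$,
\begin{equation}\label{eqn:subexp}
\sum_{j\le J}\Xi_j^T\le e^{o(J)}\quad\text{as }J\to\infty.
\end{equation}
Fix a realization of the coupling with these properties. Suppose, for a contradiction, that $\sup g<M$ and $\inf g<a-2\delta$, for some $M>a$ and $\delta>0$. The constants below may depend on the realization. Let $k,L,\eta$ be given by Proposition~\ref{prop:crit}(i) for the height $u_*+\delta$.

\emph{Step 2: many rays along which $g$ is low.} The function $M-g$ is the Poisson integral of a finite measure $\sigma$. By Fatou's theorem, its nontangential limit is the density of $\sigma$ at Lebesgue-a.e.\ point. The limit is $+\infty$ at a.e.\ point for the singular part of $\sigma$. Since $\inf g<a-2\delta$, the set where $g$ has a nontangential limit less than $a-2\delta$ has positive $\sigma$-measure.

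We can therefore find $R_0$ and $F\subseteq\partial\D$ with $\sigma(F)>0$ such that, for all $x\in F$, we have $g<a-2\delta$ within distance $L$ of $[0,x)\setminus\Delta_0(R_0)$. By \eqref{eqn:growth}, an arc of length $e^{-R}$ has $\sigma$-measure at most $CRe^{-R}$. So $F$ meets at least $ce^R/R$ disjoint such arcs. For large $R\in R_0+k\Z$, we can thus choose a $1$-separated set $\mathcal W\subseteq\partial\Delta_0(R)$ of at least $ce^R/R$ points which lie on rays to $F$.

\emph{Step 3: each ray gives a chance of a near-contact.} Choose $T\subseteq\Omega$ whose interior contains $\varphi(\ol{\Delta_0(R_0+1)})$. For large $\xi$ we have $T\cap\CB^\xi=\emptyset$, so that $U\ge u$.

For $w\in\mathcal W$, choose $\eps=2^{-j}$ comparable to $\dist(\varphi(w),\partial\Omega)$ and $z\in\frac\eps4\Z^2$ such that $B(z,\eps)$ contains $\varphi(\ol{\Delta_w(1)})$ and meets $\partial\Omega$. By the distortion theorem, $j\le CR$ and each pair $(j,z)$ is chosen for a bounded number of points $w$. If $R$ is large, then $z\in B(0,3/4)$ and $\dist(z,T)\ge\eps^{1/2}$. For large $\xi$ the open disk $B(z,\eps)$ meets $\CB^\xi$, so that $H_h(S,B(z,\eps))<u$.

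Given $(\CB^\xi,\Fh^\xi)$, the field $\wt h=h\circ\varphi^\xi-g^\xi$ is a zero-boundary GFF on $\D$. Let $v$ be the point of $[0,w]$ at distance $R_0$ from $0$. With conditional probability at least $e^{-(1-\eta)R}-o(1)$, a path of $\wt h$-height less than $u_*+\delta$ joins $\Delta_v(1)$ to $\Delta_w(1)$ within distance $L$ of $[v,w]$. Its image under $\varphi^\xi$ joins $T$ to $B(z,\eps)$ and has $h$-height at most
\[(u_*+\delta)+(a-2\delta)+o(1)<u.\]
In this case $z$ is counted by $N_j^T(u)$. Summing over $w\in\mathcal W$ gives
\[\sum_{j\le CR}\Xi_j^T\ge c\,e^{\eta R}/R,\]
which contradicts \eqref{eqn:subexp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Choose $b$ and then $r$ so that $B(0,2r)\subseteq O_b\subseteq B(0,1/2)$ with probability at least $1-\eps/2$. By Proposition~\ref{prop:tight}, if $u$ is large then the ball contains a circuit in $\Ann(0;r/2,r)$ with probability at least $1-\eps/2$. We also take $u$ so large that $a=u-u_*>b$. The event
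\[E=\{\Omega\subseteq O_b\subseteq B(0,1/2)\}\]
then has probability at least $1-\eps$. We will show that $\Omega=O_a$ on $E$.

Let $\CG$ be generated by $A$, $\A_b$ and $\Fh_{A\cup\A_b}$. Let $\CG'$ be generated by $\CG$, $\A_a$ and $\Fh_{A\cup\A_a}$. Then $E\in\CG$. On $E$, the domain $\Omega$ is a component of $\D\setminus(A\cup\A_b)$. By (L2) and (L3), given $\CG$ the field on $\Omega$ is $\Fh_A$ plus a zero-boundary GFF on $\Omega$.

By Lemma~\ref{lem:barrier}, on $E$ every component of $\D\setminus\A_a$ which meets $\Omega$ is disjoint from $A$, hence is contained in $\Omega$. So given $\CG'$, the field on $\Omega$ is $a-\nu_a$ plus a zero-boundary GFF on $\Omega\setminus\A_a$. Comparing conditional means, we find that
\[\Fh_A=a-\E[\nu_a\mid\CG]\le a\quad\text{on }\Omega.\]
Lemma~\ref{lem:gap} now gives $\Fh_A=a$ on $\Omega$, and hence $\nu_a(\Omega)=0$. Comparing conditional covariances, the Green's functions satisfy $G_\Omega=\E[G_{\Omega\setminus\A_a}\mid\CG]$. Since $G_{\Omega\setminus\A_a}\le G_\Omega$, they are a.s.\ equal. Therefore $\Omega=O_a$.
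\end{proof}

\subsection{Proof of Theorem~\ref{thm:fps}}
We first prove the theorem along our sequence, with $\CB^\xi_{a+u_*}(\rho)$ in place of $\CB_a^\xi(\rho)$. Part (ii) is Lemma~\ref{lem:barrier}.

For part (i), fix $b\in(0,a)$ and $\eps>0$. Choose $s$ so that Proposition~\ref{prop:large} applies to $u=s+b+u_*$, and so that $O_s\subseteq B(0,1/2)$ with probability at least $1-\eps$. Let $\varphi\colon\D\to O_s$ be the Riemann map and put $\wt h=h\circ\varphi-s$. We use tildes for objects defined from this zero-boundary GFF. By (F1), $\varphi(\wt O_b)=O_{s+b}$.

Suppose that $O_s\subseteq B(0,1/2)$. A path of height less than $u$ from $S_{1/2}$ into $\varphi(B(0,\rho))$ ends with the image of a path in $\ol{B(0,\rho)}$ which starts from $S_\rho$. The latter has $\wt h$-height less than $b+u_*+o(1)$, so it lies in $\wt\CB^\xi_{a+u_*}(\rho)$. By Proposition~\ref{prop:large}, every limit of $\wt\CB^\xi_{a+u_*}(\rho)$ therefore contains $\partial\wt O_b$ with probability at least $1-2\eps$. The law of $\wt h$ does not depend on $\eps$. Hence every limit $A$ of $\CB^\xi_{a+u_*}(\rho)$ a.s.\ contains $\partial O_b$.

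A given M\"obius automorphism of $\D$ maps $S_{\rho'}$ into $S_\rho$ if $\rho'$ is close to $1$. It follows that $A$ contains $\partial O_b(z)$ for all rational $z$. As $\A_b$ is nowhere dense, $A\supseteq\A_b$. Letting $b\uparrow a$ and using (F2) proves (i).

It remains to remove the dependence on the sequence. Choose $a_0$ and $r$ so that the event $E=\{O_{a_0}\subseteq B(0,1/2),\ \CR(O_{a_0})>r\}$ has probability greater than $1/2$. Put
\[\Lambda^\xi=\inf\{u:\CR(\D\setminus\CB_u^\xi(1/2))<r\},\qquad\Lambda=\inf\{a:\CR(O_a)<r\},\]
where the conformal radius is $0$ if the ball contains $0$. For every $\xi$, let $\mu_\xi$ be a median of $\Lambda^\xi-\Lambda$. By what we have proved, applied to rational $a\ge a_0$, we have $\Lambda^\xi-\Lambda\to u_*$ in probability on $E$. Hence $\mu_\xi\to u_*$ along each sequence as in Section~\ref{sec:crit}. After we multiply $D^\xi$ by $e^{-\xi\mu_\xi}$, every sequence $\xi\to\infty$ has a subsequence with $u_*=0$. This completes the proof.\qed

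\section{Proofs of Theorems~\ref{thm:sle} and~\ref{thm:dist}}\label{sec:final}

From now on we use the normalization of Theorem~\ref{thm:fps}.

\subsection{Balls centered at a point}
Let $h$ be as in Theorem~\ref{thm:sle}. The process $X_t=h_{e^t}(0)+Qt$ is a two-sided Brownian motion with drift $Q$. The field $h-h_{|\cdot|}(0)$ is independent of $X$, and its law is invariant under dilations and inversion. For $w\in\R$, put
\[\tau=\inf\{t\in\R:X_t=w\},\qquad\wh h(z)=h(e^\tau/z)+Q\tau-w.\]

\begin{lemma}\label{lem:zoom}
The following hold as $\xi\to\infty$, uniformly in $w$.
\begin{enumerate}[(i)]
\item For each $\delta>0$, the total variation distance between the laws of $\wh h$ and $h$ on $\Ann(0;\delta,1)$ tends to $0$.
\item The variable $H_h(\{0\},\partial B(0,e^{\tau+1}))-w$ is bounded above in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $G=\sup_{t\le0}X_t$ is exponential with rate $2Q$. Given $G<w$, the process $X_{\tau+\cdot}$ is a Brownian motion with drift $Q$ by the strong Markov property. Given a value $G\ge w$, it is such a Brownian motion until it hits $G$, by Williams' decomposition and time reversal theorems \cite{wil}. For fixed $L$ we have $\p[w\le G\le w+L]\le2QL\to0$. This proves (i).

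For $k\in\Z$, let $Y_k$ be the variable of Lemma~\ref{lem:tail} for the field $h(e^k\cdot)$. Let $Z_k$ be the oscillation of $X$ on $[k,k+2]$. The corresponding circuit and crossing at scale $e^k$ have total $h$-height at most $X_k+Z_k+Y_k$. Their union over $k\le\tau$ is connected, accumulates at $0$, and reaches $\partial B(0,e^{\tau+1})$. The metric is lower semicontinuous, $x\mapsto x^{\theta/\xi}$ is subadditive, and the $Y_k$ are independent of $X$. For (ii) it is therefore enough to bound
\[\sum_k\E\big[e^{\theta(X_k+Z_k-w)};\,k\le\tau\big].\]

For $k\ge0$, the variable $Z_k$ is independent of $(X_t)_{t\le k}$, and
\[(e^{\theta^2/2}-1)\,\E[e^{\theta X_k};k\le\tau]\le\E[e^{\theta X_{k+1}}-e^{\theta X_k};k\le\tau].\]
The right side telescopes to at most $Ce^{\theta w}$. The term $k=-1$ is at most $\E e^{\theta Z_{-1}}$.

For $k\le-2$, the conditional probability that $k\le\tau$, given $X$ on $[k,0]$, is at most $2Q(w-X_k)_+$. Since $Z_k$ is independent of $X_{k+2}$, the $k$th term is at most $CQ\,\E e^{-\theta|X_{k+2}-w|/2}$. The walk $(X_{-n})_{n\ge0}$ makes $O(1/Q)$ visits to any unit interval on average, so these terms also have a bounded sum.
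\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sle}]
Fix $\eta>0$. Let $a$ be a large multiple of $\pi$, to be chosen below, and put $w=\xi^{-1}\log R_\xi-a$. We change coordinates by $z\mapsto e^\tau/z$, applying Theorem~\ref{thm:conf} conditionally on $X$. The ball becomes the ball of radius $e^{\xi a}$ about $\infty$ for the field $\wh h-2Q\log|\cdot|$. Let $\Omega^\xi$ be the component of its complement containing $0$. By inversion invariance, we have to show that $\Omega^\xi/\CR(\Omega^\xi)$ converges to the inside of an $\SLE_4$ loop. Note that this rescaled domain does not depend on $a$.

On $\D$, a whole-plane GFF with average $0$ on $\partial\D$ can be written as $\wt h+f$. Here $\wt h$ is a zero-boundary GFF and $f$ is harmonic with $f(0)=0$. By Lemma~\ref{lem:zoom}(i), for any fixed $\delta$ we can couple so that $\wh h=\wt h+f$ on $\Ann(0;\delta,1)$ with probability tending to $1$. We choose $r$, then $a$, then $\delta$, so that for large $\xi$ each of the following has probability at least $1-\eta$.
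\begin{itemize}
\item We have $|f|\le\eta$ on $\ol{B(0,r)}$.
\item Some circuit in $\Ann(0;r/2,r)$ lies within distance $e^{\xi(a-1)}$ of the center of the ball. This uses Lemma~\ref{lem:zoom}(ii) and Proposition~\ref{prop:tight}, and the uniformity in $w$.
\item We have $\wt O_{a-2\eta}\subseteq B(0,r/2)$ and $\ol{B(0,\delta)}\subseteq\wt O_{a+2\eta}$.
\end{itemize}
On these events, Theorem~\ref{thm:fps} shows that $\wt\CB^\xi_{a-2\eta}(r)$ and $\wt\CB^\xi_{a+2\eta}(r/2)$ avoid $\ol{B(0,\delta)}$, except with probability $o(1)$. Also, $Q\log|\cdot|\to0$ uniformly on $\Ann(0;\delta,1)$. So inside the circuit our ball contains $\wt\CB^\xi_{a-2\eta}(r)$, and inside $B(0,r/2)$ it is contained in $\wt\CB^\xi_{a+2\eta}(r/2)$. Thus $\Omega^\xi$ lies between two domains which converge to $\wt O_{a+2\eta}$ and $\wt O_{a-2\eta}$.

By (F1) and (F2), the ratio of the conformal radii of these last two domains tends to $1$ in probability as $\eta\to0$, uniformly in $a$. If two nested domains have nearly the same conformal radius, then their normalized Riemann maps are close on compact sets. Hence $\Omega^\xi/\CR(\Omega^\xi)$ is close in probability to $\wt O_a/\CR(\wt O_a)$. The theorem now follows from (F4).
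\end{proof}

\subsection{Distances between sets}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Put $H^\xi(t)=H_h(K_1^t,K_2^t)$. It is decreasing in $t$, and tight by Proposition~\ref{prop:tight}. We claim that for $s<t$,
\begin{equation}\label{eqn:cauchy}
(H^\xi(t)-H^{\xi'}(s))_+\to0\quad\text{in probability as }\xi,\xi'\to\infty.
\end{equation}
Assume this, and let $m^\pm(t)$ be the upper and lower limits of $\E\arctan H^\xi(t)$. Then $m^+(t)\le m^-(s)$ whenever $s<t$. If $t$ is a continuity point of the monotone function $m^+$, it follows that $H^{\xi'}(s)-H^{\xi'}(t)\to0$ in probability as $\xi'\to\infty$ and then $s\uparrow t$. By \eqref{eqn:cauchy}, $H^\xi(t)$ is then Cauchy in probability, as required.

To prove \eqref{eqn:cauchy}, apply a map $z\mapsto c/(z-z_0)$, with $z_0\in K_1$, which takes the complement of $K_1^s$ into $B(0,1/4)$. Let $F_t$ and $T_t$ be the images of $K_1^t$ and $K_2^t$. The claim depends only on the field modulo additive constant on $B(0,1/2)$. By absolute continuity, we may therefore take $h$ to be a zero-boundary GFF on $\D$. The additional term $Q\log|c/z^2|$ from \eqref{eqn:coord} can be ignored. Indeed, it is positive near $0$ and tends to $0$ elsewhere, and by Theorem~\ref{thm:fps}(ii) paths of bounded height from $F_t$ are unlikely to come near $0$.

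Take $s'\in(s,t)$ and a smooth $0\le f\le1$ with $f=0$ on $F_{s'}$ and $f=1$ off $F_t$. For $L>0$, Theorem~\ref{thm:fps} applies to $h+Lf$ by absolute continuity. Let $\Lambda_L$ be the infimum of the levels at which the first passage set of this field meets $T_s$. A path from $S_{1/2}$ to $T_t$ contains a path from $F_t$ to $T_t$ on which $f=1$. So part (i) of the theorem gives
\begin{equation}\label{eqn:lower}
L+H^\xi(t)\le H_{h+Lf}(S_{1/2},T_t)\le\Lambda_L+o(1).
\end{equation}
In particular, $\Lambda_L>\pi$ with high probability if $L$ is large. For $\pi\le a<\Lambda_L$, the set $T_s$ lies in a relatively compact complementary component of the first passage set at level $a$. Part (ii) of the theorem then gives
\begin{equation}\label{eqn:upper}
\Lambda_L\le H_{h+Lf}(S_\rho,T_s)+o(1)\quad\text{as }\xi'\to\infty\text{ and then }\rho\to1,
\end{equation}
where the height is now computed with parameter $\xi'$.

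We bound the right side. By Proposition~\ref{prop:tight}, there is a connected union of paths in $F_{s'}$, of tight height, which contains a circuit separating $T_s$ from $F_s$ and a circuit in $\Ann(0;1/2,3/4)$. By Theorem~\ref{thm:fps}(i), $H_h(S_\rho,B(0,1/2))$ is bounded above in probability as $\xi'\to\infty$, with a bound which does not depend on $\rho$. The function $f$ vanishes on all of these paths. Joining them to a path from $T_s$ to $F_s$ shows that, with high probability if $L$ is large,
\[H_{h+Lf}(S_\rho,T_s)\le L+H^{\xi'}(s)+o(1).\]
Since $\Lambda_L$ does not depend on $\xi$ or $\xi'$, combining this with \eqref{eqn:lower} and \eqref{eqn:upper} proves \eqref{eqn:cauchy}.
\end{proof}

\appendix

\section{The LQG metric is conformally covariant}\label{app:conf}

Here we fix $\xi>0$ and prove Theorem~\ref{thm:conf}. The idea is that the pullback of the metric by the exponential map is translation invariant, so that the uniqueness theorem applies to it.

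We use the following statement \cite[Theorem~1.13]{dgunique}. Suppose that $h\mapsto\wt D_h$ measurably assigns a lower semicontinuous length metric to each whole-plane GFF plus a continuous function. Suppose that it satisfies locality, Weyl scaling and translation covariance. Suppose also that for a whole-plane GFF and each annulus $\mathcal A$, the lengths across and around $r\mathcal A$, divided by $r^{\xi Q}e^{\xi h_r(0)}$, are tight in $(0,\infty)$ as $r$ varies. Then $\wt D=cD$ for a deterministic $c>0$.

Write $\varphi^*h=h\circ\varphi+Q\log|\varphi'|$. Call $\varphi$ \emph{admissible} if, for $h$ of GFF type, a.s.\ $\ell_{\varphi^*h}(P)=\ell_h(\varphi\circ P)$ for all $P$. This property is local and is preserved by composition. Complex affine maps have it, by \cite[Definition~1.7 and Proposition~1.9]{dgunique}.

\begin{lemma}\label{lem:exp}
For $t\in\C$, every local branch of $z\mapsto\log(e^z+t)$ is admissible.
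\end{lemma}

\begin{proof}
For a path $P$ in a horizontal strip of height less than $2\pi$, put $\wt\ell_h(P)=\ell_{\log^*h}(e^P)$. Extend $\wt\ell_h$ additively to all paths, and let $\wt D_h$ be the infimum of $\wt\ell_h$ over connecting paths. Locality and Weyl scaling are inherited from $\ell$. So is translation covariance, because $\exp$ conjugates translations to complex dilations.

We compare $\wt\ell$ with $\ell$ by the argument of \cite{gmlocal}. By Weyl scaling we may assume that $h$ is a whole-plane GFF. Let $E(z,r)$ be the event that both the $\ell$- and the $\wt\ell$-length around $\Ann(z;2r,3r)$ are less than $C$ times each of the two lengths across $\Ann(z;r,2r)$. Take $z=0$ and $r$ small. The images of these annuli under $\exp$ are nearly round, and $(\log^*h)_r(1)-h_r(0)$ is Gaussian with bounded mean and variance. Hence all four lengths, divided by $r^{\xi Q}e^{\xi h_r(0)}$, are tight in $(0,\infty)$. So (D1) applies if $C$ is large. By the Borel-Cantelli lemma, its conclusion a.s.\ holds for all large $K$ on each bounded set.

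Now take a path $P$. Choose $(z,r)$ as in (D1) with $P(0)\in B(z,r)$, follow $P$ until it leaves $B(z,2r)$, and repeat. Each completed piece crosses $\Ann(z;r,2r)$. It is thus surrounded by a circuit whose $\wt\ell$-length is at most $C$ times the $\ell$-length of the piece. The outermost circuits form a connected set which comes within $O(2^{-K})$ of both ends of $P$. We let $K\to\infty$, use the lower semicontinuity of the metric in the exponential chart, and sum over partitions of $P$. This gives $\wt\ell\le C\ell$. In the same way, $\ell\le C\wt\ell$.

The tightness condition for $\wt D$ follows. Disjoint compact sets are at positive distance, so short paths do not leave a chart, and the length functional of $\wt D$ is $\wt\ell$.

It remains to check lower semicontinuity. Suppose that $x_n\to x$, $y_n\to y\ne x$ and $\wt D(x_n,y_n)\le L$. Then $D(x,y)\le CL$, so some path of finite length joins $x$ to $y$. By the events $E(z,r)$, each of $x$ and $y$ is surrounded by small circuits whose $\wt\ell$-length and $\wt D$-distance to that point are arbitrarily small. For large $n$, any path from $x_n$ to $y_n$ meets both circuits. Hence $\wt D(x,y)\le L$.

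The uniqueness theorem now gives $\wt\ell=c\ell$. Thus $\exp$ multiplies lengths by $c$, a translation preserves them, and $\log$ divides them by $c$. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:closed}
Suppose that $\varphi_n$ are admissible and converge locally uniformly to a conformal map $\varphi$. Then $\varphi$ is admissible.
\end{lemma}

\begin{proof}
Let $h$ be a whole-plane GFF and let $V$ be a disk which is relatively compact in the domain of $\varphi$. Then $\varphi_n^*h\to\varphi^*h$ a.s.\ in $H^{-1}(V)$. On a slightly larger disk, $\varphi_n^*h$ is a zero-boundary GFF plus an independent harmonic function, and these harmonic functions are tight. The laws of $\varphi_n^*h|_V$ are therefore uniformly absolutely continuous with respect to a fixed law. By Lusin's theorem, measurable functions of $\varphi_n^*h|_V$ converge in probability. Hence along a subsequence, a.s.\ for all rational open disks $B,B'\subseteq V$, the internal distances satisfy
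\[D_h(\varphi_n(B),\varphi_n(B');\varphi_n(V))=D_{\varphi_n^*h}(B,B';V)\to D_{\varphi^*h}(B,B';V).\]

Let $P$ be a path in $V$ from $x\in B$ to $y\in B'$. The limit above is at most $\ell_{\varphi^*h}(P)$. Shrinking $B,B'$ and using lower semicontinuity gives $D_h(\varphi(x),\varphi(y))\le\ell_{\varphi^*h}(P)$. Summing over partitions, $\ell_h(\varphi\circ P)\le\ell_{\varphi^*h}(P)$. Conversely, for large $n$ the path $\varphi\circ P$ joins $\varphi_n(B)$ to $\varphi_n(B')$ in $\varphi_n(V)$. So the limit is also at most $\ell_h(\varphi\circ P)$, and the reverse inequality follows in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conf}]
By locality and affine covariance, it suffices to treat a neighborhood of $0$ when $\varphi(0)=0$ and $\varphi'(0)=1$. On a small disk, the maps $(1-t)z+t\varphi(z)$ for $t\in[0,1]$ are univalent. They form the flow of a time-dependent holomorphic vector field.

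The flow of $\beta e^{\alpha z}\partial_z$, for $\alpha\ne0$, is conjugate by an affine map to the maps of Lemma~\ref{lem:exp}, so it is admissible. Finite sums of such fields are dense in the holomorphic vector fields on a disk. We approximate our vector field by one which is piecewise constant in time with values among these sums, and apply the Lie-Trotter product formula. This shows that near $0$ the map $\varphi$ is a uniform limit of compositions of admissible maps. Lemma~\ref{lem:closed} completes the proof.
\end{proof}

\end{document}
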